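\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
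\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Goss's Riemann hypothesis at integral exponents]{Goss's Riemann hypothesis for Drinfeld modules at integral exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zeros of the dual Goss $L$-function of an effective $t$-motive of rank $r$ over $\FF_q(\theta)$, at a positive integral exponent and at any place $v$. With finitely many exceptions, their valuations form exactly $r\deg v$ shifted geometric progressions. The proof realizes the $L$-function as a value of a theta function which satisfies a Frobenius functional equation. We deduce that Goss's Riemann hypothesis, in the form asserting that the zeros generate a finite extension, holds at all integral exponents for every Drinfeld module over $\FF_q(\theta)$ with $r\deg v<p$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and Background}
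Two questions are asked about every $L$-function: what its special values are, and where its zeros lie. For the characteristic $p$ valued $L$-functions of Goss, much is known about the first. Taelman's class number formula \cite{Tae12} and its extensions \cite{Fan15,ANDTR20} express special values as regulators. Building on these results, Gezmi\c{s} and Green \cite{GG26} recently wrote the value $L(\phi^{\vee},k)$, for a Drinfeld module $\phi$ of rank $r$ and an integer $k\geq 1$, as an $r\times r$ determinant of Mellin transforms. The present paper concerns the second question, for the same $L$-functions and the same exponents.

A Goss $L$-function depends on a pair $(x,y)$, where $y$ is a $p$-adic exponent. For fixed $y$ it is an entire power series in $x^{-1}$ over a local field. Goss \cite[Conj.~4]{Gos00} proposed the following analogue of the generalized Riemann hypothesis: \emph{for each $y$, the maximal separable subextension of the field generated by the zeros is finite.} He made this conjecture for Drinfeld modules and their higher dimensional analogues, at the infinite place and at all finite places. He also stated a stronger version \cite[Conj.~5]{Gos00}, which allows at most one zero on each large circle, but later found counterexamples to it \cite{Gos04}.

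For the zeta function of $\FF_q[\theta]$, the conjecture was proved by Wan \cite{Wan96} and Diaz-Vargas \cite{DV96} when $q=p$, and by Sheats \cite{She98} for all $q$. B\"ockle \cite{Boc13} treated one curve of genus one, and Kramer-Miller and Upton \cite{KMU23} treated the zeta functions of all ordinary curves. These results concern objects of rank one, and they rest on locating a dominant term in the coefficients. In higher rank one knows that the $L$-functions are entire \cite{TW96,Boc02}. At integral exponents, Caruso and Gazda \cite{CG24} showed that the valuation at a place $v$ of the $j$-th coefficient grows at least at the rate $q^{j/(r\deg v)}$. To locate the zeros one needs bounds in the opposite direction, and therefore a reason why the coefficients do not cancel. We know of no earlier result of this kind for a general Drinfeld module of rank at least two.

We supply such a reason at integral exponents. We show that the coefficients are, up to explicit factors, the values of finitely many analytic functions along a Frobenius orbit. These functions cannot all vanish, because the constant coefficient of the $L$-function is one of their values.

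\subsection{Summary of Main Results}
Let $\FF_q$ be a finite field of characteristic $p$. We put $A:=\FF_q[\theta]$, $K:=\FF_q(\theta)$ and $\bK:=\FF_q(t)$. We fix a place $v$ of $\bK$, finite or infinite, of degree $m$. We denote by $\bK_v$ the completion, by $\CC_v$ the completion of an algebraic closure of $\bK_v$, and by $\ord$ the valuation with $\ord(\bK_v^{\times})=\ZZ$.

Let $M$ be an \emph{effective $t$-motive} over $K$ of rank $r$. Thus $M$ is a free $K[t]$-module with a Frobenius semilinear map $\tau$, given on a basis $\mathbf{m}$ by
\[
\tau\mathbf{m}=\Theta\mathbf{m},\qquad \Theta=\Theta(\theta)\in\Mat_r(K[t]),\qquad \det\Theta=c\,(t-\theta)^{\dim M},\quad c\in K^{\times}.
\]
Every abelian Anderson module has such a $t$-motive \cite{And86}, and Drinfeld modules give $\dim M=1$. Choose a non-zero $\delta\in A$ such that $\Theta$ has entries in $A[\delta^{-1}][t]$ and $c\in A[\delta^{-1}]^{\times}$. If $v$ is finite, we also require that the corresponding prime of $A$ divides $\delta$. For a monic prime $\fp\nmid\delta$ of degree $d$ with a root $\alpha$, put $\Theta_{\fp}:=\Theta(\alpha^{q^{d-1}})\cdots\Theta(\alpha)$. For $k\in\ZZ$, we define
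\begin{equation}\label{E:L}
L(M^{\vee},k;X):=\prod_{\fp\nmid\delta}\det\left(\Id-X^{\deg\fp}\,\fp(t)^{-k}\,\Theta_{\fp}^{-1}\right)^{-1}\in 1+X\bK[[X]].
\end{equation}
This is the dual Goss $L$-function at the exponent $y=k$, in the variable $X=t^k/x$ if $v=\infty$ and $X=1/x$ if $v$ is finite. Enlarging $\delta$, or inserting Euler factors at the bad primes, affects only finitely many zeros. When $M$ comes from a Drinfeld module $\phi$ we write $L(\phi^{\vee},k;X)$. Up to those Euler factors and the substitution $t=\theta$, its value at $X=1$ for $v=\infty$ is the special value studied in \cite{GG26}.

Zeros are always taken in $\CC_v$ and counted with multiplicity. We let $Z(s)$ be the number of zeros with $\ord X\geq -s$.

\begin{theorem}\label{T:1}
Let $M$ be an effective $t$-motive over $K$ of rank $r$ and let $k\geq 1$. There are positive rational numbers $\sigma_1,\dots,\sigma_{rm}$, rational numbers $b_1,\dots,b_{rm}$ and an integer $d_0$ with the following property. Apart from finitely many, the zeros of $L(M^{\vee},k;X)$ can be labelled $X_{i,d}$, for $1\leq i\leq rm$ and $d\geq d_0$, so that
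\[
-\ord X_{i,d}=\sigma_i\,q^{md}+b_i,
\]
and so that zeros with different indices $d$ have different absolute values. In particular,
\[
Z(s)=r\log_q s+O(1)\qquad (s\to\infty),
\]
and every sufficiently large circle $|X|=R$ contains at most $rm$ zeros.
\end{theorem}

There is no hypothesis on $q$, on the reduction of $M$, or on its uniformizability. Theorem \ref{T:1} also shows that the rate $q^{j/(r\deg v)}$ of \cite{CG24} cannot be improved for any of these $L$-functions. At the exponent $k=0$, the number of zeros is governed by the dimension instead of the rank.

\begin{theorem}\label{T:2}
Let $M$ be an effective $t$-motive over $K$ of rank $r$ and dimension $n\geq1$. Suppose that $(t-\theta)\Theta^{-1}\in\Mat_r(K[t])$, as is the case for Drinfeld modules. Then the zeros of $L(M^{\vee},0;X)$ satisfy $Z(s)=n\log_q s+O(1)$, and every sufficiently large circle contains at most $nm\binom{r}{n}$ of them.
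\end{theorem}

Together these give our application to Goss's conjecture.

\begin{corollary}\label{C:RH}
Let $\phi$ be a Drinfeld module of rank $r$ over $K$ and let $k\in\ZZ$. Let $\mathbf{E}$ be the extension of $\bK_v$ generated by the zeros of $L(\phi^{\vee},k;X)$.
\begin{itemize}
\item[(i)] All but finitely many zeros have degree at most $rm$ over $\bK_v$.
\item[(ii)] The maximal tamely ramified subextension of $\mathbf{E}/\bK_v$ is finite.
\item[(iii)] If $rm<p$, then $\mathbf{E}/\bK_v$ is finite.
\end{itemize}
The same statements hold for $L(M^{\vee},k;X)$, for every effective $t$-motive $M$ of rank $r$ and every $k\geq1$.
\end{corollary}

Thus, at the infinite place, Goss's conjecture holds at every integral exponent for all Drinfeld modules over $K$ of rank less than $p$.

The proofs proceed as follows. Anderson's trace formula gives the $L$-function as a determinant, some of whose columns are series indexed by $j\geq0$, like the logarithms in a regulator (Proposition \ref{P:det}). We extend these series to all $j\in\ZZ$ and let their argument $z$ vary in a punctured disc. The resulting determinant $\cD(X;z)$ satisfies a functional equation under $z\mapsto z^{q^m}$. At the original argument all but one of the new terms vanish, so the $L$-function is exactly a value of $\cD$ (Theorem \ref{T:theta}). Hence $\cD\neq0$, and its leading terms at the centre of the disc determine the Newton polygon. The rank one prototype of Theorem \ref{T:theta} is the formula of Anderson and Thakur for power sums \cite{AT90}. Bilateral series of this shape appear as sections of the bundles of Hartl and Pink \cite{HP04}, although we do not use their theory.

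\begin{remark}
The bound $rm$ is attained. For $\phi_t=\theta+\tau^r$, the matrix $\Theta$ is a monomial matrix attached to an $r$-cycle. Hence \eqref{E:L} is a power series in $X^r$, and for $m=1$ each large circle contains either $0$ or $r$ zeros.
\end{remark}

\begin{remark}
We do not prove Goss's conjecture in full. Our method does not apply to exponents $y\notin\ZZ$, and when $rm\geq p$ it does not control the wild part of $\mathbf{E}/\bK_v$.
\end{remark}

The paper is organized as follows. In \S\ref{S:2}, we put all places on the same footing and recall the trace formula. In \S\ref{S:3}, we construct the theta function. In \S\ref{S:4}, we study the Newton polygon and prove Theorem \ref{T:1}, Theorem \ref{T:2} and Corollary \ref{C:RH}.

\section{Preliminaries and Background}\label{S:2}

\subsection{Admissible matrices}
Let $F$ be a field containing $\FF_q$. For $\Phi\in\Mat_r(F(\theta))$, we let $\deg\Phi$ be the largest degree of an entry, and we put
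\[
\Phi_0:=\Id,\qquad \Phi_j(\theta):=\Phi(\theta^{q^{j-1}})\cdots\Phi(\theta^q)\Phi(\theta)\quad(j\geq1).
\]
If $\Phi$ has no pole in $\overline{\FF}_q$, we define
\[
L(\Phi;X):=\prod_{\fp}\det\left(\Id-X^{\deg\fp}\,\Phi_{\deg\fp}(\alpha_{\fp})\right)^{-1}\in1+XF[[X]].
\]
Here $\fp$ runs over all monic primes of $A$ and $\alpha_{\fp}$ is a root of $\fp$. A different root permutes the factors of $\Phi_{\deg\fp}(\alpha_{\fp})$ cyclically, which does not change the determinant.

From now on $F:=\bK_v$.

\begin{definition}\label{D:adm}
A matrix $\Phi\in\GL_r(F(\theta))$ is \emph{admissible} if there are $x\in F$ and a non-zero $\delta\in A$ such that the following hold.
\begin{itemize}
\item[(i)] We have $x=\zeta+\pi$, where $\ord\pi=1$ and $\zeta\in F$ is a root of $\delta$ of degree $m$ over $\FF_q$.
\item[(ii)] The entries of $\Phi$ lie in $F[\theta,(x-\theta)^{-1}]$ and vanish at the roots of $\delta$. The entries of $\Phi^{-1}$ lie in $F[\theta,\delta^{-1}]$.
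\item[(iii)] The space $N:=\ker\big((\Phi^{-1})(x)\big)\subseteq F^r$ is non-zero. Moreover, either $N=F^r$ or the pole of $\Phi$ at $x$ is simple.
\end{itemize}
In this case we put $n:=\dim N$.
\end{definition}

\begin{lemma}\label{L:reduction}
In the situation of Theorem \ref{T:1} (resp.\ Theorem \ref{T:2}), there is an admissible $\Phi$ with $n=r$ (resp.\ $n=\dim M$) such that $L(\Phi;X)$ is the product of $L(M^{\vee},k;X)$ and a polynomial. Moreover, $L(\Phi;X)$ is not a polynomial.
\end{lemma}

\begin{proof}
Start with $\Phi:=(t-\theta)^{-k}(\Theta^{\tr})^{-1}$. Its Euler factors at the primes $\fp\nmid\delta$ are those in \eqref{E:L}.

If $v$ is finite, take $x:=t$, and let $\zeta$ be the element of the constant field of $F$ which is congruent to $t$. If $v=\infty$, replace $\Phi(\theta)$ by $\Phi(1/\theta)$ and $\delta$ by $\theta^{1+\deg\delta}\delta(1/\theta)$, and take $x:=1/t$ and $\zeta:=0$. This substitution permutes the Euler factors at the primes different from $\theta$, and it discards the factor at $\theta$.

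In both cases, multiply $\Phi$ by a large power of $\delta^{q-1}$. The Euler factors at the primes dividing $\delta$ become $1$. The others are unchanged, since the norm of $\delta(\alpha_{\fp})$ lies in $\FF_q^{\times}$. Conditions (i) and (ii) now hold. If $k\geq1$, then $\Phi^{-1}$ vanishes at $x$, so $N=F^r$. In the situation of Theorem \ref{T:2}, the elementary divisors of $\Phi^{-1}$ at $x$ are $1$ and $x-\theta$, and the latter occurs $\dim M$ times. This gives (iii).

For the last assertion it suffices to show that $L(M^{\vee},k;X)$ is not a rational function of $X$. Let $\fp\nmid\delta$, and let $R_{\fp}\subset\bK$ be the valuation ring of $\fp(t)$. In \eqref{E:L}, the factors at the primes different from $\fp$ are units of $R_{\fp}[[X]]$. The determinant at $\fp$ has leading coefficient in $\FF_q^{\times}\,\fp(t)^{-rk-\dim M}$, which is not in $R_{\fp}$. Hence $L(M^{\vee},k;X)^{-1}\notin R_{\fp}[[X]]$ for every $\fp\nmid\delta$. On the other hand, a rational function in $1+X\bK[[X]]$ lies in $R_{\fp}[[X]]$ for almost all $\fp$.
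\end{proof}

\subsection{The Cartier operator and Anderson's trace formula}
Each $f\in F(\theta)$ can be written uniquely as $\sum_{i=0}^{q-1}\theta^if_i(\theta^q)$ with $f_i\in F(\theta)$. We set $\cC(f):=f_{q-1}$. The operator $\cC$ is $F$-linear, it is compatible with extension of $F$, and it satisfies
\begin{equation}\label{E:cartier}
\cC\big(h(\theta^q)f\big)=h\,\cC(f),\qquad \cC\Big(\frac1{z-\theta}\Big)=\frac1{z^q-\theta},\qquad \deg\cC(f)\leq\frac{\deg f+1}{q}-1 .
\end{equation}
It preserves polynomials. It sends a polar part of order at most $e$ at $z$ to a polar part of order at most $\lceil e/q\rceil$ at $z^q$. For $\Phi\in\Mat_r(F(\theta))$, we define an operator on column vectors by $U_{\Phi}f:=\cC(\Phi f)$.

\begin{theorem}[{Anderson \cite{And00}; see \cite[\S8.3]{BP09} for general coefficients}]\label{T:trace}
Let $\Phi\in\Mat_r(F[\theta])$, and let $\mu\geq1$ satisfy $(q-1)\mu\geq\deg\Phi$. Then $U_{\Phi}$ preserves the space $F[\theta]^r_{<\mu}$ of polynomial vectors of degree less than $\mu$, and
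\[
L(\Phi;X)=\det\big(1-XU_{\Phi}\mid F[\theta]^r_{<\mu}\big).
\]
\end{theorem}

\section{The $L$-function as a value of a theta function}\label{S:3}
Throughout this section $\Phi$ is an admissible matrix. We put
\[
U:=U_{\Phi},\qquad Q:=q^m,\qquad g:=nm,\qquad x_j:=x^{q^j},\qquad \varepsilon_j:=\frac{1}{x_j-\theta}.
\]
The $x_j$ are distinct and transcendental over $\FF_q$. In particular, $\Phi(x_j)$ is invertible for $j\geq1$.

\subsection{A determinant formula}
Let $e$ be the order of the pole of $\Phi$ at $x$, and put $e_j:=\lceil e/q^j\rceil$. Fix $a\geq1$ with $q^a\geq e$, and $\mu\geq1$ with $(q-1)\mu\geq\deg\Phi$. Set $\cP_0:=F[\theta]^r_{<\mu}$. For $j\geq1$, put $N_j:=\Phi_{j-1}(x_1)N$ and
\[
\cP_j:=\varepsilon_jN_j\oplus\varepsilon_j^2N_j\oplus\dots\oplus\varepsilon_j^{e_j}N_j .
\]
Note that $\cP_j=\varepsilon_jN_j$ for $j\geq a$. If $N\neq F^r$, then $e=1$, and the residue of $\Phi$ at $x$ has its columns in $N$, because it is killed by $(\Phi^{-1})(x)$. In all cases \eqref{E:cartier} gives
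\begin{equation}\label{E:levels}
U\cP_j\subseteq\cP_0+\cP_1+\cP_{j+1}\qquad(j\geq0).
\end{equation}

Let $z$ be a new variable, treated as a scalar by $\cC$, and define
\[
B(z):=\cC\left(\frac{\Phi(\theta)-\Phi(z)}{z-\theta}\right).
\]
We view $B(z)$ as a linear map $F^r\to\cP_0\oplus\cP_1$ whose matrix has entries in $F[z,(x-z)^{-1}]$. By \eqref{E:cartier}, for $\bu\in F^r$ we have
\begin{equation}\label{E:shift}
U\Big(\frac{\bu}{z-\theta}\Big)=\frac{\Phi(z)\bu}{z^q-\theta}+B(z)\bu .
\end{equation}
For $j\geq0$ we set $G_j(z):=B(z^{q^j})\Phi_j(z)$.

Put $E':=\cP_0\oplus\dots\oplus\cP_{a-1}$ and $E:=E'\oplus\cP_a$, so that $UE'\subseteq E$. Fix a basis $f_1,\dots,f_{\ell}$ of $E'$ and a basis $\bu_1,\dots,\bu_n$ of $N$. The $f_i$ and the $\varepsilon_a\Phi_{a-1}(x_1)\bu_i$ form a basis of $E$. Taking determinants in this basis, we define an alternating $n$-linear form on $E$, with values in $F[X]$, by
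\[
\langle w_1,\dots,w_n\rangle:=\det\big[(1-XU)f_1,\dots,(1-XU)f_{\ell},w_1,\dots,w_n\big].
\]

\begin{proposition}\label{P:det}
Let $W:=\varepsilon_1-\sum_{j\geq0}X^{j+1}G_j(x_1)$, regarded as a map $N\to E[[X]]$. Then
\[
X^{n(a-1)}L(\Phi;X)=\langle W\bu_1,\dots,W\bu_n\rangle .
\]
\end{proposition}

\begin{proof}
We approximate $\Phi$ by matrices to which Theorem \ref{T:trace} applies, in the spirit of \cite{TW96,CG24}. For a multiple $l>a$ of $m$, put
\[
\Phi^{[l]}:=\frac{x_l-\theta}{\zeta-\theta}\,\Phi=\Phi+\pi^{q^l}\frac{\Phi}{\zeta-\theta}.
\]
This matrix has no pole at $\zeta$, since $\Phi(\zeta)=0$. We mark the objects attached to it with a superscript $[l]$, keeping the same spaces $\cP_j$ and the same bases. As $l\to\infty$, the series $L(\Phi^{[l]};X)$ tends to $L(\Phi;X)$ coefficientwise. Likewise $U^{[l]}|_{E'}\to U|_{E'}$, and $G_j^{[l]}(x_1)\to G_j(x_1)$ for each $j$.

The relations \eqref{E:levels} and \eqref{E:shift} hold for $\Phi^{[l]}$. Since $\Phi^{[l]}(x_l)=0$, the operator $U^{[l]}$ preserves $V:=\cP_0\oplus\dots\oplus\cP_l$. We claim that
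\begin{equation}\label{E:finite}
L(\Phi^{[l]};X)=\det(1-XU^{[l]}\mid V).
\end{equation}
Let $h:=\prod_{j=1}^l(x_j-\theta)^{e_j}$ and $\Phi':=h(\theta^q)\Phi^{[l]}/h(\theta)$. We have $h(\theta^q)=\prod_{j=0}^{l-1}(x_j-\theta)^{qe_{j+1}}$, with $qe_{j+1}\geq e_j$ and $e_l=1$. Hence $\Phi'$ is a polynomial matrix, of degree at most $(q-1)(\mu+\deg h)$. It has the same Euler factors as $\Phi^{[l]}$, and $U_{\Phi'}(hf)=hU^{[l]}f$. Theorem \ref{T:trace} therefore gives \eqref{E:finite} with $V$ replaced by $\widetilde V:=h^{-1}F[\theta]^r_{<\mu+\deg h}$. If $N=F^r$, then $\widetilde V=V$. Otherwise $\widetilde V/V=\bigoplus_{j=1}^l\varepsilon_j(F^r/N_j)$. On this quotient $U^{[l]}$ raises the index $j$ by \eqref{E:shift}, so it is nilpotent. This proves the claim.

For $\bu\in N$, put $w(\bu):=\sum_{j=1}^lX^{j-1}\varepsilon_j\Phi^{[l]}_{j-1}(x_1)\bu$. By \eqref{E:shift}, the sum telescopes to give
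\[
(1-XU^{[l]})w(\bu)=\varepsilon_1\bu-\sum_{j=0}^{l-1}X^{j+1}G^{[l]}_j(x_1)\bu=:W^{[l]}\bu\in E[X].
\]
Let $Y$ be the endomorphism of $V[X]$ which is the identity on $\cP_j$ for $j\neq a$, and which sends $\varepsilon_a\Phi_{a-1}(x_1)\bu$ to $w(\bu)$. Its determinant is $(\rho_lX^{a-1})^n$, where $\rho_l:=\prod_{j=1}^{a-1}(x_l-x_j)/(\zeta-x_j)$ tends to $1$. The composite $(1-XU^{[l]})Y$ preserves $E[X]$, and by \eqref{E:levels} it is unipotent on the quotient. Taking determinants, we obtain
\[
(\rho_lX^{a-1})^nL(\Phi^{[l]};X)=\langle W^{[l]}\bu_1,\dots,W^{[l]}\bu_n\rangle^{[l]}.
\]
Letting $l\to\infty$ finishes the proof.
\end{proof}

\subsection{The terms of negative index}
For $j\geq1$, we define matrices over $F(z^{1/q^j})$ by
\[
\Phi_{-j}(z):=\Phi(z^{1/q^j})^{-1}\cdots\Phi(z^{1/q})^{-1},\qquad G_{-j}(z):=B(z^{1/q^j})\Phi_{-j}(z).
\]
With this definition we have
\begin{equation}\label{E:cocycle}
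G_{j+1}(z)=G_j(z^q)\Phi(z)\qquad\text{for all }j\in\ZZ .
\end{equation}
The next lemma is the key to the construction.

\begin{lemma}\label{L:terminate}
The entries of $H(z):=B(z)\Phi(z)^{-1}$ lie in $F[z,\delta(z)^{-1}]$. For $\bu\in N$, we have
\[
G_{-1}(x_1)\bu=-\varepsilon_1\bu,\qquad G_{-j}(x_1)\bu=0\quad(j\geq2).
\]
Consequently $W\bu=-\sum_{j\in\ZZ}X^{j+1}G_j(x_1)\bu$.
\end{lemma}

\begin{proof}
We have
\[
H(z)=\cC\left(\frac{\Phi(\theta)\Phi(z)^{-1}-\Id}{z-\theta}\right).
\]
After multiplication by $(x-\theta)^e$, the numerator has entries in $F[\theta,z,\delta(z)^{-1}]$ and vanishes for $\theta=z$. It is therefore divisible by $z-\theta$, which proves the first assertion. We may now put $z=x$. Since $(\Phi^{-1})(x)\bu=0$, we get
\[
G_{-1}(x_1)\bu=H(x)\bu=\cC\Big(\frac{-\bu}{x-\theta}\Big)=-\varepsilon_1\bu.
\]
For $j\geq2$, write
\begin{equation}\label{E:negative}
G_{-j}(z)=H(z^{1/q^j})\,\Phi(z^{1/q^{j-1}})^{-1}\cdots\Phi(z^{1/q})^{-1}.
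\end{equation}
Every factor is regular at $z=x_1$, and there the last factor kills $\bu$.
\end{proof}

\subsection{The theta function}
Let $\cO$ be the ring of series $f=\sum_{\alpha\in\ZZ[1/q]}f_{\alpha}T^{\alpha}$, with $f_{\alpha}\in F$, which have finitely many non-zero terms with $\alpha$ below any given bound and which satisfy $\ord f_{\alpha}+q\alpha\to\infty$ as $\alpha\to\infty$. It is an integral domain. We put
\[
\nu_0(f):=\min\{\alpha\mid f_{\alpha}\neq0\},\qquad \nu_1(f):=\min_{\alpha}\,(\ord f_{\alpha}+q\alpha).
\]
For a matrix, $\nu_0$ and $\nu_1$ denote the minimum over the entries. A family in $\cO$ along which both $\nu_0$ and $\nu_1$ tend to infinity is summable in $\cO$.

We regard elements of $\cO$ as functions of $z:=\zeta^q+T$. The substitution $z\mapsto z^Q$ is then the $F$-algebra endomorphism $T^{\alpha}\mapsto T^{Q\alpha}$. For $d\geq0$, evaluation at
\[
z_d:=x_{1+md}=\zeta^q+\pi^{qQ^d}
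\]
is a homomorphism $\cO\to\CC_v$, and
\begin{equation}\label{E:eval}
\ord f(z_d)\geq\nu_1(f)+q(Q^d-1)\nu_0(f).
\end{equation}
Hence evaluation commutes with the sums above. Suppose that $f\neq0$ has leading term $f_{\alpha}T^{\alpha}$. Applying \eqref{E:eval} to $f-f_{\alpha}T^{\alpha}$, we find
\begin{equation}\label{E:leading}
\ord f(z_d)=q\alpha Q^d+\ord f_{\alpha}\qquad\text{for all large }d .
\end{equation}

\begin{lemma}\label{L:estimate}
The entries of each $G_j$ lie in $\cO$. There is a constant $\kappa$ such that
\[
\min\{\nu_0(G_j),\nu_1(G_j)\}\geq q^{j-1}-\kappa(|j|+1)\qquad\text{for all }j\in\ZZ .
\]
\end{lemma}

\begin{proof}
We have $z^{q^i}=\zeta'+T^{q^i}$, where $\zeta'$ is one of the $m$ conjugates of $\zeta$. We expand each factor of $G_j$ in powers of $T^{q^i}$. The implied constants below do not depend on $i$ or $j$.

Let $f\in F[z,(x-z)^{-1}]$. As $\ord(x-\zeta')\leq1$, the $s$-th Taylor coefficient of $f$ at $\zeta'$ has valuation at least $-s-O(1)$. Thus for $i\geq0$ we have $f(z^{q^i})\in\cO$, with $\nu_0$ and $\nu_1$ bounded below. If $f(\zeta')=0$, then both are at least $q^i-O(1)$. The first estimate applies to the entries of $B$ and the second to those of $\Phi$. This proves the lemma for $j\geq0$.

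Now let $f\in F[z,\delta(z)^{-1}]$. Since $\delta$ has coefficients in $\FF_q$, the Laurent coefficients of $f$ at $\zeta'$ are bounded. Thus for $i<0$ we have $f(z^{q^i})\in\cO$, with $\nu_0$ and $\nu_1$ bounded below. By Lemma \ref{L:terminate} and \eqref{E:negative}, for $j<0$ the matrix $G_j$ is a product of $|j|$ matrices with such entries. This proves the lemma for $j<0$.
\end{proof}

We define the bilateral series $\cR:=\sum_{j\in\ZZ}X^{j+1}G_j(z)$. Our \emph{theta function} is the linear form on $\bigwedge^nF^r$ given by
\[
\cD(X;z)(w_1\wedge\dots\wedge w_n):=X^{-n(a-1)}\langle\cR w_1,\dots,\cR w_n\rangle .
\]
We write $\cD(X;z)=\sum_{i\in\ZZ}D_i(z)X^i$. We also write $L(\Phi;X)=\sum_ic_iX^i$, with $c_i=0$ for $i<0$.

\begin{theorem}\label{T:theta}
Each $D_i$ is a well-defined linear form on $\bigwedge^nF^r$ with values in $\cO$, and the following statements hold.
\begin{itemize}
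\item[(i)] We have the functional equation $\cD(X;z)=X^{g}\,\cD(X;z^Q)\circ\bigwedge^n\Phi_m(z)$.
\item[(ii)] For $\xi:=(-1)^n\bu_1\wedge\dots\wedge\bu_n$, we have $L(\Phi;X)=\cD(X;x^q)\,\xi$.
\item[(iii)] Put $\xi_d:=\big(\bigwedge^n\Phi_{md}(x_1)\big)\xi$. Then $c_{i+gd}=D_i(z_d)\,\xi_d$ for all $i\in\ZZ$ and $d\geq0$.
\item[(iv)] There is $\eta>0$ such that $\ord c_i\geq\eta\,Q^{i/g}-\eta^{-1}$ for all $i\geq 0$.
\end{itemize}
\end{theorem}

\begin{proof}
The form $\langle\,\cdot\,\rangle$ has coefficients in $F[X]$. Hence $D_i$ is a sum indexed by the tuples $(j_1,\dots,j_n)$ with $j_1+\dots+j_n=i+O(1)$. Each summand is a linear combination, with bounded coefficients, of products of entries of $G_{j_1},\dots,G_{j_n}$. Let $J:=\max_sj_s$. Then
\[
J\geq i/n-O(1),\qquad i-(n-1)J-O(1)\leq j_s\leq J .
\]
For fixed $i$, there are finitely many tuples with $J$ below any given bound. By Lemma \ref{L:estimate}, both $\nu_0$ and $\nu_1$ of the summand are at least $q^{J-1}-O(|J|+1)$. Therefore the sum converges in $\cO$. For $i\geq0$ the implied constants can be chosen independently of $i$, so that $\nu_1(D_i)\geq\eta'q^{i/n}-O(1)$ for some $\eta'>0$.

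By \eqref{E:cocycle} we have $G_{j+m}(z)=G_j(z^Q)\Phi_m(z)$. Shifting every $j_s$ by $m$ gives (i). Evaluating term by term at $z_0=x^q$, we obtain (ii) from Lemma \ref{L:terminate} and Proposition \ref{P:det}. Iterating (i) gives $D_{i+gd}(z)=D_i(z^{Q^d})\circ\bigwedge^n\Phi_{md}(z)$, and evaluating at $z_0$ gives (iii). Finally, (iv) follows from (ii), from \eqref{E:eval} with $d=0$, and from the bound for $\nu_1(D_i)$, because $q^{i/n}=Q^{i/g}$.
\end{proof}

\begin{remark}
For the Carlitz module with $k=0$ and $v=t$, we may take $\Phi=\theta^{q-1}/(t-\theta)$. Then $B(z)=t^{q-1}\varepsilon_1/(z-t)$, and Proposition \ref{P:det} gives $c_d=t^{q^d-1}\prod_{j=1}^d(t-t^{q^j})^{-1}$. Its valuation is $q^d-d-1$. For $q=3$ this agrees with the first row of \cite[Fig.~1]{CG24}.
\end{remark}

\section{Newton polygons and proofs of the main results}\label{S:4}
We fix $\Phi$ as in Lemma \ref{L:reduction} and keep the notation of \S\ref{S:3}. By Theorem \ref{T:theta}(iv), the series $L(\Phi;X)$ is entire. Its large zeros are those of $L(M^{\vee},k;X)$, so it suffices to treat $L(\Phi;X)$. For $i\in\ZZ$, put
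\[
\alpha_i:=\liminf_{d\to\infty}\,Q^{-d}\ord c_{i+gd}.
\]
Theorem \ref{T:theta}(iv) shows that $\eta\,Q^{i/g}\leq\alpha_i\leq\infty$.

\subsection{Vertices of the Newton polygon}
Suppose that some $\alpha_i$ is finite. For every $\sigma>0$, the quantity $\alpha_i-\sigma i$ tends to infinity as $|i|\to\infty$. Avoiding countably many values, we fix $\sigma>0$ such that its minimum is attained at a single index $i_0$.

\begin{lemma}\label{L:vertex}
Let $\cS$ be an infinite set of positive integers along which $Q^{-d}\ord c_{i_0+gd}$ tends to $\alpha_{i_0}$. For all large $d\in\cS$, the Newton polygon of $L(\Phi;X)$ has a vertex at $i_0+gd$. There are exactly $i_0+gd$ zeros with $\ord X\geq-\sigma Q^d$, and none with $\ord X=-\sigma Q^d$.
\end{lemma}

\begin{proof}
We must show that $i_0$ is the only index minimizing $Q^{-d}\ord c_{i+gd}-\sigma i$. By Theorem \ref{T:theta}(iv), this quantity is at least $\eta\,Q^{i/g}-\eta^{-1}-\sigma i$. It therefore exceeds $\alpha_{i_0}-\sigma i_0+1$ for all $i$ outside a finite set which does not depend on $d$. For each of the remaining indices $i\neq i_0$, its lower limit is $\alpha_i-\sigma i>\alpha_{i_0}-\sigma i_0$.
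\end{proof}

\subsection{Positive exponents}

\begin{proof}[Proof of Theorem \ref{T:1}]
Here $n=r$ and $g=rm$. After identifying $\bigwedge^rF^r$ with $F$, the $D_i$ are elements of $\cO$ and the $\xi_d$ are non-zero scalars. Let $I:=\{i\mid D_i\neq0\}$. Since $1=c_0=D_0(z_0)\xi$, we have $0\in I$. By Theorem \ref{T:theta}(i), the set $I$ is stable under translation by $g$.

We have $\xi_{d+1}=\det\Phi_m(z_d)\,\xi_d$. Apply \eqref{E:leading} to $\det\Phi_m$ and to $D_i$. By Theorem \ref{T:theta}(iii), for each $i\in I$ and all large $d$ we obtain
\begin{equation}\label{E:exact}
\ord c_{i+gd}=\alpha_iQ^d+\beta d+\gamma_i .
\end{equation}
Here $\alpha_i$, $\beta$ and $\gamma_i$ are rational, and $\beta$ does not depend on $i$. For $i\notin I$ we have $c_{i+gd}=0$.

Thus Lemma \ref{L:vertex} applies with $\cS$ the set of all positive integers. For large $d$, there are exactly $g$ zeros with
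\begin{equation}\label{E:annulus}
\sigma Q^d<-\ord X<\sigma Q^{d+1},
\end{equation}
and every large zero lies in one of these annuli. The values of $-\ord X$ in \eqref{E:annulus} are the slopes of the Newton polygon between its vertices at $i_0+gd$ and $i_0+g(d+1)$. By \eqref{E:exact}, this part of the polygon is a translate of the lower convex hull of the points
\[
(i,\ \alpha_iQ^d+\gamma_i),\qquad i\in I,\quad i_0\leq i\leq i_0+g .
\]
Which of these points are vertices is decided by the signs of finitely many affine functions of $Q^d$. Hence the answer does not depend on $d$ once $d$ is large. The $g$ slopes therefore have the form $\sigma_iQ^d+b_i$ with fixed rational numbers $\sigma_i$ and $b_i$, and $\sigma_i\geq\sigma>0$ by \eqref{E:annulus}. Finally, \eqref{E:annulus} gives $Z(s)=g\log_Qs+O(1)=r\log_qs+O(1)$.
\end{proof}

\subsection{The exponent zero}
When $n<r$, the vector $\xi_d$ moves with $d$, and individual values $D_i(z_d)\xi_d$ may cancel. The following analogue of the Poincar\'e--Perron theorem shows that this cannot happen many times in a row.

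\begin{lemma}\label{L:perron}
Let $i\in\ZZ$ be such that $c_{i+gd}\neq0$ for infinitely many $d$. Then $\alpha_i$ is finite. Moreover, there is a constant $C'$ such that any $\binom rn$ consecutive large integers include some $d$ with $\ord c_{i+gd}\leq\alpha_iQ^d+C'd$.
\end{lemma}

\begin{proof}
Put $h:=\binom rn$ and $y_d:=c_{i+gd}$. The $h+1$ linear forms $D_i,D_{i+g},\dots,D_{i+gh}$ are linearly dependent over the domain $\cO$. Choose a non-trivial relation $\sum_{l\in\Lambda}p_lD_{i+gl}=0$, where $\Lambda\subseteq\{0,\dots,h\}$ and all $p_l\in\cO$ are non-zero. By Theorem \ref{T:theta}(iii) and \eqref{E:leading}, there are constants $\lambda_l$ such that, for large $d$,
\begin{equation}\label{E:rec}
\sum_{l\in\Lambda}p_l(z_d)\,y_{d+l}=0,\qquad \ord p_l(z_d)=\lambda_lQ^d+O(1).
\end{equation}

Let $\omega_d:=\min_{d'\geq d}\ord y_{d'}$, which is finite by hypothesis. Solving \eqref{E:rec} for its first term gives $\omega_d\geq\omega_{d+1}-O(Q^d)$. Summing, we find $\omega_d=O(Q^d)$. Hence $\alpha_i$ is finite.

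Now put $\epsilon_d:=\ord y_d-\alpha_iQ^d$, so that $\liminf Q^{-d}\epsilon_d=0$. Let $l_0$ and $l_1$ be the smallest and the largest $l\in\Lambda$ at which $\lambda_l+\alpha_iQ^l$ takes its minimum value $\lambda$. If $l$ does not attain the minimum, then the valuation of the $l$-th term of \eqref{E:rec} exceeds $\lambda Q^d$ by a fixed positive multiple of $Q^d$ for large $d$. Solve \eqref{E:rec} for the term $l_0$ and shift the index. With $h':=l_1-l_0$, we obtain constants $\rho,C>0$ such that
\[
\epsilon_d\geq\min\{\epsilon_{d+1},\dots,\epsilon_{d+h'},\rho\,Q^d\}-C\qquad\text{for all large }d .
\]
Since $\liminf Q^{-d}\epsilon_d=0$, we must have $h'\geq1$. Put $u_d:=\min\{\epsilon_d,\dots,\epsilon_{d+h'-1}\}$. Then
\[
u_d\geq\min\{u_{d+1},\rho\,Q^d\}-C .
\]

The inequality $u_d+C<\rho\,Q^d$ holds for arbitrarily large $d$. Whenever it holds for a large $d$, the last display gives $u_{d+1}\leq u_d+C$, and hence $u_{d+1}+C<\rho\,Q^{d+1}$. By induction, $u_{d+1}\leq u_d+C$ for all large $d$. Thus $u_d\leq C'd$ for some $C'>0$ and all large $d$. As $h'\leq h$, this proves the lemma.
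\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
By Lemma \ref{L:reduction}, the series $L(\Phi;X)$ is not a polynomial. Hence some $\alpha_i$ is finite by Lemma \ref{L:perron}, and $\sigma$ and $i_0$ are defined. Apply Lemma \ref{L:perron} to $i_0$, and let $\cS$ be the set of $d$ which satisfy its inequality. Then $Q^{-d}\ord c_{i_0+gd}$ tends to $\alpha_{i_0}$ along $\cS$, and large consecutive elements $d<d'$ of $\cS$ satisfy $d'-d\leq\binom rn$. By Lemma \ref{L:vertex}, the number of zeros with $\sigma Q^d\leq-\ord X\leq\sigma Q^{d'}$ is
\[
g(d'-d)\leq nm\binom rn .
\]
This bounds the number of zeros on a large circle. It also gives $Z(s)=g\log_Qs+O(1)=n\log_qs+O(1)$.
\end{proof}

\subsection{The field generated by the zeros}

\begin{proof}[Proof of Corollary \ref{C:RH}]
For a Drinfeld module and $k<0$, the matrix $(t-\theta)^{-k}(\Theta^{\tr})^{-1}$ becomes polynomial after multiplication by a large power of $\delta^{q-1}$. By Theorem \ref{T:trace}, the $L$-function is then a polynomial, and there is nothing to prove.

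In the remaining cases every large circle contains at most $rm$ zeros. This follows from Theorem \ref{T:1} if $k\geq1$, and from Theorem \ref{T:2} with $n=1$ if $k=0$. By the Weierstrass preparation theorem, the zeros on such a circle are the roots of a polynomial over $\bK_v$ of degree at most $rm$. This proves (i).

It follows that $\mathbf{E}/\bK_v$ is normal and that its group of automorphisms has finite exponent. The Galois group of a tamely ramified Galois extension of a local field is an extension of one procyclic group by another. Such a group is finite if it has finite exponent. This proves (ii).

Finally, suppose that $rm<p$. By (i), all but finitely many zeros generate extensions of degree less than $p$. These extensions are separable and tamely ramified, so (iii) follows from (ii).
\end{proof}

\end{document}
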